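\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage[sc]{mathpazo}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\betti}{\beta_1^{(2)}}
\newcommand{\psl}{\operatorname{PSL}_2(\R)}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Cdim}{Confdim}
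\DeclareMathOperator*{\osc}{osc}

\title{\bf Exotic representations of finitely presented groups via effective resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Burger, Iozzi and Monod \cite{BIM} and Delzant and Py \cite{DP} constructed irreducible, or \emph{exotic}, actions of automorphism groups of trees and of \(\psl\) on the infinite-dimensional real hyperbolic space \(\H^\infty\). In this article, we give a construction of actions on \(\H^\infty\) that applies to every finitely presented group \(\Gamma\). If \(R\) is the effective resistance of a Cayley graph of \(\Gamma\) and \(t>0\) is small, we show that the graph embeds equivariantly in \(\H^\infty\) in such a way that \(\cosh d_{\H^\infty}=e^{tR}\). The resulting action is non-elementary if and only if the first \(\ell^2\)-Betti number of \(\Gamma\) is positive, and this number is, up to an explicit factor, the speed of the random walk in \(\H^\infty\). The action is convex cocompact when \(\Gamma\) is hyperbolic with boundary of conformal dimension less than two. In particular, all such groups are \(\CAT(-1)\).
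\end{abstract}

\tableofcontents

\section{Introduction}

Let \(\H^\infty\) be the separable infinite-dimensional real hyperbolic space. Gromov proposed in \cite[\S6]{Gromov} to study the groups that act on it. The space \(\H^\infty\) is much less accommodating than a general Gromov hyperbolic space: for instance, a Kazhdan group always fixes a point in it. The basic problem is therefore: \emph{which groups act on \(\H^\infty\) in a non-elementary way, and which act convex cocompactly?}

The first actions that do not come from finite dimension were found by Burger, Iozzi and Monod \cite{BIM}. They embedded any tree \((T,d)\) in \(\H^\infty\), equivariantly under \(\Aut(T)\), so that \(\cosh d_{\H^\infty}=e^{td}\). Delzant and Py \cite{DP} then constructed irreducible actions of \(\psl\), and Monod and Py \cite{MP,MP2} constructed and classified those of \(\Isom(\H^n)\). Here \emph{irreducible} means that no proper hyperbolic subspace and no point at infinity is preserved, and we will call any irreducible representation into \(\Isom(\H^\infty)\) \emph{exotic}. Xu \cite{Xu} obtained further exotic representations of surface groups by bending. Fillastre, Long and Xu \cite{FLX} realised one of the Delzant--Py representations through the mixed area of plane convex bodies, and explained why this model is special to dimension two. All these constructions start from a group that already acts on a tree or on a real hyperbolic space. Duchesne and Simon \cite{DS} asked for which metric spaces an embedding of the Burger--Iozzi--Monod kind exists.

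In the present article, we show that every finitely presented group carries a natural invariant metric of this kind. Let \(X\) be a connected graph. The (free) \emph{effective resistance} between two vertices is
\begin{equation}\label{eq:def R}
R(x,y)\coloneqq\sup\Big\{|u(x)-u(y)|^2 \;\Big|\; \sum_{e}|u(e^+)-u(e^-)|^2\leq 1\Big\}~,
\end{equation}
where \(u\) ranges over the real functions on the vertices and \(e\) over the edges. We say that \(X\) is a \emph{\((D,L)\)-graph} if its vertices have degree at most \(D\) and if, for some field \(\F\), the space \(H_1(X;\F)\) is spanned by the cycles of length at most \(L\). Examples are trees of bounded degree, \(1\)-skeleta of simply connected simplicial complexes of bounded degree, and Cayley graphs of finitely presented groups or, more generally, of groups of type \(\mathrm{FP}_2(\F)\). No curvature assumption is made.

\begin{theorem}\label{thm:graphs}
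For all \(D,L\geq1\) there is \(t_0>0\) such that the following holds for every \((D,L)\)-graph \(X\) and every \(0<t\leq t_0\):
\begin{enumerate}[label=(T\arabic*), topsep=2pt, itemsep=0pt]
\item\label{T1} There is a map \(\iota_t\colon X\to\H^\infty\) such that, for all vertices \(x,y\),
\[\cosh d_{\H^\infty}\big(\iota_t(x),\iota_t(y)\big)=e^{tR(x,y)}\]
(Theorem~\ref{thm:kernel} and Corollary~\ref{cor:embedding}).
\item\label{T2} The map \(\iota_t\) is equivariant for a continuous representation \(\rho_t\colon\Aut(X)\to\Isom(\H^\infty)\) (Corollary~\ref{cor:embedding}).
\end{enumerate}
\end{theorem}

In particular, the effective resistance of a \((D,L)\)-graph is a Gromov hyperbolic metric, with a constant that depends only on \(D\) and \(L\).

For a Cayley graph, the behaviour of \(\rho_t\) is governed by two classical invariants: the first \(\ell^2\)-Betti number \(\betti(\Gamma)\) and, for a hyperbolic group, the Ahlfors regular conformal dimension \(\Cdim(\partial\Gamma)\) of the boundary.

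\begin{theorem}\label{thm:groups}
Let \(\Gamma\) be an infinite group that is finitely presented, or merely of type \(\mathrm{FP}_2\) over some field. Let \(X\) be its Cayley graph for a finite generating set \(S\), and let \(0<t<t_0\). The representation \(\rho_t\colon\Gamma\to\Isom(\H^\infty)\) has the following properties:
\begin{enumerate}[label=(T\arabic*), start=3, topsep=2pt, itemsep=0pt]
\item\label{T3} The simple random walk \((Z_n)\) on \(X\) satisfies almost surely (Proposition~\ref{prop:speed})
\[\lim_{n\to\infty}\frac1n\, d_{\H^\infty}\big(\iota_t(1),\iota_t(Z_n)\big)=\frac{t}{|S|}\,\betti(\Gamma)~.\]
\item\label{T4} It is non-elementary if and only if \(\betti(\Gamma)>0\). In this case, its restriction to the subspace spanned by the limit set is an exotic representation (Propositions~\ref{prop:nonelem} and~\ref{prop:exotic}).
\item\label{T5} It is convex cocompact if \(\Gamma\) is a non-elementary hyperbolic group with \(\Cdim(\partial\Gamma)<2\). When \(\Gamma\) is one-ended, the converse holds (Propositions~\ref{prop:cc} and~\ref{prop:converse}).
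\end{enumerate}
\end{theorem}

Point \ref{T4} says that \emph{every finitely presented group with positive first \(\ell^2\)-Betti number has an exotic representation}. It is classical that such a group has an affine isometric action on a Hilbert space without fixed point \cite{BV}, but this only yields an action on \(\H^\infty\) that fixes a point at infinity. A link with negative curvature was found by Osin \cite{Osin15}: if the group also surjects onto \(\mathbb Z\), then it has a non-elementary action on a tree. We need no such assumption. On the other hand, finite generation alone is not enough, see \S\ref{sec:necessity}.

As closed convex subsets of \(\H^\infty\) are \(\CAT(-1)\), point \ref{T5} has the following consequence.

\begin{corollary}\label{cor:cat}
Every non-elementary hyperbolic group whose boundary has Ahlfors regular conformal dimension less than \(2\) acts properly and cocompactly by isometries on a proper \(\CAT(-1)\) space, namely on a closed convex subset of \(\H^\infty\).
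\end{corollary}

Gromov asked whether every hyperbolic group acts geometrically on a \(\CAT(-1)\) space, see \cite[p.~193]{Gromov} and \cite{DS}. A counterexample has been announced in \cite{OpenAI}, so some hypothesis is needed. Ours is a quasi-isometry invariant, and it does not require that any complex, splitting or finite quotient of the group be known. Two earlier results use the same hypothesis. Bourdon \cite{Bourdon16} obtained a proper affine isometric action on a Hilbert space. Haïssinsky \cite{Haissinsky} proved that if the boundary is also planar, then the group is virtually convex cocompact in \(\H^3\). Corollary~\ref{cor:cat} is a uniformisation theorem of the latter kind without the planarity assumption, and without passing to a subgroup of finite index. Note that boundaries of conformal dimension less than \(2\) can be Menger curves \cite{Bourdon97}.

Let us outline the proof of Theorem~\ref{thm:graphs}, which occupies Section~\ref{sec:model}. Fix a vertex \(o\) and let \(G(x,y)=k_y(x)\) be the Green function grounded at \(o\). We must show that \(1-e^{-2tG}\) is a kernel of positive type. To a function \(f\) on \([0,\infty)\) with primitive \(F\), we attach the linear operator \(T_f\) on the space of functions of finite energy that sends each \(k_y\) to \(F\circ k_y\). On a tree, \(T_fT_g=T_{fg}\). On a \((D,L)\)-graph, we show that this identity holds approximately for slowly varying functions. In particular, after a truncation, the operator attached to \(e^{-2ts}\) is invertible for all small \(t\). It is the identity for \(t=0\), so it stays positive, and this is the required inequality. The topological hypothesis enters only once: the level sets of \(k_y\) are coarsely connected, by an argument of Babson--Benjamini \cite{BB} and Timár \cite{Timar}. The other tools are Widman's hole-filling trick, a lemma of Krein and Lax on symmetrisable operators, and the Cotlar--Stein lemma.

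Theorem~\ref{thm:groups} is proved in Section~\ref{sec:rep}. In Section~\ref{sec:comparison}, we compare \(\rho_t\) with the constructions recalled above.

Two questions are left open. The first one is: \emph{is a hyperbolic group with \(\Cdim(\partial\Gamma)<2\) convex cocompact in some finite-dimensional \(\H^n\)?} Our limit sets span infinite-dimensional subspaces, so another idea would be needed. The second one is: \emph{is \(\rho_t\) always geometrically finite, in a sense that allows infinite point stabilisers?} We only treat the convex cocompact case.

\section{Hyperbolic model for graphs with short cycles}\label{sec:model}

In this section, we prove Theorem~\ref{thm:graphs}. We fix a \((D,L)\)-graph \(X\). Multiple edges are allowed, and loops are discarded since they do not affect \(R\). The letters \(C\) and \(c\) denote positive constants that depend only on \(D\) and \(L\) and may change from line to line.

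\subsection{Hyperbolic space and kernels}\label{sec:hyp}

Let \(\mathcal H\) be a separable infinite-dimensional real Hilbert space, and endow \(\R\oplus\mathcal H\) with the form \(B\big((a,h),(a',h')\big)=aa'-\langle h,h'\rangle\). Then
\[\H^\infty=\{x=(a,h)\mid a>0,\ B(x,x)=1\}~,\qquad \cosh d_{\H^\infty}(x,y)=B(x,y)~.\]
Rescaling vectors so that \(a=1\) identifies \(\H^\infty\) with the open unit ball of \(\mathcal H\) and \(\partial_\infty\H^\infty\) with the unit sphere. This is the Klein model.

An isometric action on \(\H^\infty\) is \emph{elementary} if it fixes a point of \(\H^\infty\cup\partial_\infty\H^\infty\) or preserves a geodesic line. An action with a bounded orbit has a fixed point. If an action is non-elementary, then its limit set is infinite and the group contains a non-abelian free subgroup. We refer to \cite{DSU} for these facts.

A symmetric function \(\beta\colon Y\times Y\to[0,\infty)\), equal to \(1\) on the diagonal, is a \emph{kernel of hyperbolic type} if for one, equivalently every, point \(o\in Y\) the kernel
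\begin{equation}\label{eq:hyp type}
(x,y)\mapsto\beta(x,o)\beta(y,o)-\beta(x,y)
\end{equation}
is of positive type. In this case, by \cite[\S3]{MP2}, there is a map \(\iota\) from \(Y\) to a real hyperbolic space, whose image lies in no proper closed hyperbolic subspace, such that \(\cosh d(\iota(x),\iota(y))=\beta(x,y)\). It is unique up to a unique isometry. Hence the bijections of \(Y\) that preserve \(\beta\) act isometrically on this space, and \(\iota\) is equivariant.

\subsection{Space of functions of finite energy}

We regard \(X\) as a metric graph whose edges are intervals of length one, with Lebesgue measure \(\mathrm dx\). Let \(\D\) be the space of functions \(u\colon X\to\R\) that are absolutely continuous on each closed edge and have finite energy \(\E(u)\coloneqq\E(u,u)\), where
\[\E(u,v)\coloneqq\int_X u'v'\dd x~.\]
Fix a vertex \(o\). We have \(|u(x)-u(y)|^2\leq d_X(x,y)\,\E(u)\), so \(\D_o\coloneqq\{u\in\D\mid u(o)=0\}\) is a Hilbert space for \(\E\), and for each point \(y\in X\) there is a unique \(k_y\in\D_o\) such that
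\begin{equation}\label{eq:repro}
\E(u,k_y)=u(y)-u(o)\qquad\text{for all }u\in\D~.
\end{equation}
The map \(y\mapsto k_y\) is continuous, \(k_o=0\), and the \(k_y\) span a dense subspace of \(\D_o\). The bounded functions are also dense in \(\D_o\), by truncation. We set
\[G(x,y)\coloneqq\E(k_x,k_y)=k_y(x)~,\qquad R(x,y)\coloneqq\E(k_x-k_y)~.\]
On vertices, this agrees with \eqref{eq:def R}, because affine functions minimise the energy on an edge. The function \(R\) does not depend on \(o\), it satisfies \(R\leq d_X\), and
\begin{equation}\label{eq:gromov product}
2G(x,y)=R(o,x)+R(o,y)-R(x,y)~.
\end{equation}

The next lemma collects standard properties of potentials. It holds for any connected locally finite graph.

\begin{lemma}\label{lem:potential}
Let \(y,z\in X\) and \(w=k_z-k_y\).
\begin{enumerate}[label=(\roman*), topsep=2pt, itemsep=0pt]
\item The image of the measure \(|w'|^2\,\mathrm dx\) under \(w\) is the Lebesgue measure of \([w(y),w(z)]\), and \(w\) takes its values in this interval. In particular, \(0\leq k_y\leq G(y,y)\), and for every bounded Borel function \(f\),
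\begin{equation}\label{eq:flux}
\int_X f(k_y)|k_y'|^2\dd x=\int_0^{G(y,y)}f(s)\dd s~.
\end{equation}
\item If \(y\) is added to the set of vertices, then \(k_y\) is affine on each edge, and \(|k_y'|\leq1\).
\item For \(0<r<G(y,y)\), the sets \(\{k_y<r\}\) and \(\{k_y>r\}\) are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let \(f\) be bounded and continuous, with primitive \(F\). By \eqref{eq:repro},
\[\int_X f(w)|w'|^2\dd x=\E(F\circ w,w)=F(w(z))-F(w(y))~.\]
Since \(w(z)-w(y)=R(y,z)\geq0\), this identifies the image measure. It follows that \((w-w(z))_+\) and \((w(y)-w)_+\) have zero energy, so they vanish. For the last assertion, write \(k_y=k_y-k_o\).

(ii) Testing \eqref{eq:repro} with functions supported in an edge shows that \(k_y\) is affine there. If the edge has length \(\ell\) and the slope is \(p\), then \eqref{eq:flux} gives \(p^2\ell\leq|p|\ell\).

(iii) Let \(U\) be a component of \(\{k_y\neq r\}\) that contains neither \(o\) nor \(y\). The function \(v=(k_y-r)\mathbf 1_U\) lies in \(\D_o\), and \(\E(v)=\E(v,k_y)=v(y)=0\). So \(v=0\), which is absurd.
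\end{proof}

\subsection{Level sets of the Green function}

We write \(\osc_A u=\sup_A u-\inf_A u\). The following lemma is the only place where the hypothesis on \(X\) is used. The first half of its proof is the argument of \cite{BB,Timar}.

\begin{lemma}\label{lem:level}
Set \(C_1\coloneqq LD^L\sqrt{2L+1}\). Let \(y\in X\), \(0\leq s\leq G(y,y)-1\) and \(u\in\D\). There is \(r\in(s,s+1)\) such that
\[\osc_{\{k_y=r\}}u\leq C_1\Big(\int_{\{s-L<k_y\leq s+L+1\}}|u'|^2\dd x\Big)^{1/2}~.\]
\end{lemma}

\begin{proof}
Call \emph{short cycle} an embedded circle in \(X\) of length at most \(L\). Let \(r\in(s,s+1)\) be different from the values of \(k_y\) at the vertices; this excludes countably many \(r\). Then \(\Lambda_r\coloneqq\{k_y=r\}\) is a discrete set of interior points of edges, at which \(k_y'\neq0\).

Suppose that \(\Lambda_r\) is the disjoint union of two non-empty sets \(\Lambda'\) and \(\Lambda''\) such that no short cycle meets both. Counting the passages through \(\Lambda'\), with sign \(+\) if \(k_y\) increases and \(-\) if it decreases, defines a linear form on \(H_1(X;\F)\). This form vanishes on the cycles that avoid \(\Lambda'\). It also vanishes on those that avoid \(\Lambda''\), because the signed number of passages of a cycle through \(\Lambda_r\) is zero. So it vanishes on all short cycles, hence identically. But by Lemma~\ref{lem:potential}(iii), there is a closed path that goes up through a point of \(\Lambda'\), goes down through a point of \(\Lambda''\), and does not meet \(\Lambda_r\) otherwise. The form takes the value \(1\) on it, a contradiction.

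Therefore any two points of \(\Lambda_r\) are joined by a finite chain of distinct short cycles that meet \(\Lambda_r\), and
\[\osc_{\Lambda_r}u\leq \omega(r)\coloneqq\sum_{\sigma\cap\Lambda_r\neq\emptyset}\int_\sigma|u'|\dd x~,\]
where \(\sigma\) ranges over the short cycles. The set of \(r\) such that a given \(\sigma\) meets \(\Lambda_r\) has measure at most \(\int_\sigma|k_y'|\dd x\). As \(|k_y'|\leq1\), all the cycles that occur lie in \(W\coloneqq\{s-L<k_y\leq s+L+1\}\). Each edge belongs to at most \(D^L\) short cycles, so the Cauchy--Schwarz inequality gives
\[\int_s^{s+1}\omega(r)\dd r\leq L\sum_{\sigma\subset W}\|u'\|_{L^2(\sigma)}\|k_y'\|_{L^2(\sigma)}\leq LD^L\|u'\|_{L^2(W)}\|k_y'\|_{L^2(W)}~.\]
By \eqref{eq:flux}, the last factor is at most \(\sqrt{2L+1}\). It remains to choose \(r\) such that \(\omega(r)\) does not exceed its mean.
\end{proof}

We deduce that \(k_y\) and \(k_z\) are exponentially close to each other below the level \(G(y,z)\). On a tree, they coincide there.

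\begin{proposition}\label{prop:decay}
Let \(y,z\in X\), \(w=k_z-k_y\) and \(a=G(y,z)\). For every \(s\leq a-1\),
\[\sup_{\{k_y\leq s\}}|w|+\Big(\int_{\{k_y\leq s\}}|w'|^2\dd x\Big)^{1/2}\leq Ce^{-c(a-s)}~.\]
\end{proposition}

\begin{proof}
Denote by \(O(s)\) the supremum and by \(I(s)\) the integral. Both are non-decreasing in \(s\), and we set them equal to \(0\) for \(s<0\). We may assume \(a\geq1\). We have \(k_y(z)=a\leq k_y(y)\), so by \eqref{eq:repro},
\begin{equation}\label{eq:harmonic}
\E(v,w)=0\quad\text{for every }v\in\D\text{ that vanishes on }\{k_y\geq a\}~.
\end{equation}

\emph{Step 1: the maximum principle.} Let \(0<r<a\) and \(b=\sup_{\{k_y=r\}}w\). The function \(v=(w-b)_+\mathbf 1_{\{k_y\leq r\}}\) lies in \(\D\), and \(\E(v)=\E(v,w)=0\) by \eqref{eq:harmonic}. Hence \(w\leq b\) on \(\{k_y\leq r\}\). In the same way, \(w\geq\inf_{\{k_y=r\}}w\) on this set. The set contains \(o\), where \(w\) vanishes. So if \(w_A\) is the truncation of \(w\) to \([-A,A]\), with \(0<A\leq\infty\), then
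\begin{equation}\label{eq:max}
\min(O(r),A)\leq\osc_{\{k_y=r\}}w_A~.
\end{equation}

\emph{Step 2: a uniform bound.} By Lemma~\ref{lem:potential}(i), \(\E(w_A)\leq2A\). We apply Lemma~\ref{lem:level} to \(w_A\) with \(s=a-1\). Together with \eqref{eq:max}, it gives \(\min(O(a-1),A)\leq C_1\sqrt{2A}\). Taking \(A=8C_1^2\), and using Lemma~\ref{lem:potential}(i) again, we obtain
\begin{equation}\label{eq:start}
O(a-1)\leq4C_1^2~,\qquad I(a-1)\leq2\,O(a-1)\leq8C_1^2~.
\end{equation}

\emph{Step 3: hole filling} (as in \cite{Widman}). Let \(s\leq a-1\). Lemma~\ref{lem:level} and \eqref{eq:max} with \(A=\infty\) give
\begin{equation}\label{eq:O by I}
O(s)^2\leq C_1^2\big(I(s+L+1)-I(s-L)\big)~,
\end{equation}
the case \(s<0\) being trivial. Let \(\psi=\min(1,(s-k_y)_+)\). Then \(\E(\psi)\leq1\) by \eqref{eq:flux}. Since \(w\) is bounded, \(\psi^2w\in\D\), and \eqref{eq:harmonic} yields \(\int\psi^2|w'|^2=-2\int\psi w'\,w\psi'\). By the Cauchy--Schwarz inequality,
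\[I(s-L)\leq\int_X\psi^2|w'|^2\dd x\leq4\int_Xw^2|\psi'|^2\dd x\leq4\,O(s)^2~.\]
Combining this with \eqref{eq:O by I}, we get
\[I(s-L)\leq \frac{4C_1^2}{1+4C_1^2}\,I(s+L+1)~.\]
We iterate this inequality and use \eqref{eq:start}. This gives \(I(s)\leq Ce^{-c(a-s)}\) for all \(s\leq a-1\). The bound on \(O(s)\) follows from \eqref{eq:O by I} if \(s+L+1\leq a-1\), and from \eqref{eq:start} otherwise.
\end{proof}

\subsection{Operators attached to the levels}

\begin{definition}
For a \(C^2\) function \(f\) on \([0,\infty)\), let \(\|f\|_{C^2}\) be the largest of the uniform norms of \(f\), \(f'\) and \(f''\). Given an integer \(n\geq0\), we say that \(f\) is a \emph{bump at level \(n\)} if it vanishes outside \([n-1,n+1]\) and \(\|f\|_{C^2}\leq1\).
\end{definition}

The aim of this subsection is the following statement. Functions of Green kernels have been studied, for finite matrices, in \cite{DMS}. What matters for us is the estimate \eqref{eq:orthogonality}.

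\begin{proposition}\label{prop:operators}
Let \(f\) be a bump and \(F(s)=\int_0^sf\). There is a unique bounded operator \(T_f\) on \(\D_o\) such that \(T_fk_y=F\circ k_y\) for all \(y\in X\). It is self-adjoint and \(\|T_f\|\leq3\). Moreover, there is \(c_1=c_1(D,L)>0\) such that for bumps \(f\) and \(g\) at levels \(n\) and \(m\),
\begin{equation}\label{eq:orthogonality}
\|T_fT_g\|\leq Ce^{-c_1|n-m|}~.
\end{equation}
\end{proposition}

We will first define these operators on measures, where they are easy to estimate. Denote by \(\|\cdot\|_1\) the total variation norm on finite signed Borel measures on \(X\), and also the corresponding operator norm. For a bump \(f\) and \(y\in X\), set
\[\mu_y^f\coloneqq f(G(y,y))\,\delta_y-f'(k_y)|k_y'|^2\,\mathrm dx~.\]
By \eqref{eq:flux},
\begin{equation}\label{eq:mass}
\|\mu_y^f\|_1\leq3~,\qquad\mu_y^f(X)=f(0)~,\qquad\E(F\circ k_y)\leq2~.
\end{equation}
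If \(u\in\D_o\) is bounded, then \(u\,f(k_y)\in\D_o\). Applying \eqref{eq:repro} to this product and expanding its derivative, we find
\begin{equation}\label{eq:mu represents}
\int_Xu\dd\mu_y^f=\E(u,F\circ k_y)~.
\end{equation}
The density \(f'(k_y)|k_y'|^2\) depends continuously on \(y\) in \(L^1(X)\). So we may define, for every finite measure \(\mu\),
\[P_f\mu\coloneqq\int_X\mu_y^f\dd\mu(y)~,\qquad\text{and then}\quad\|P_f\|_1\leq3~.\]

\begin{lemma}\label{lem:TV}
If \(f\) and \(g\) are bumps at levels \(n\leq m\), then \(\|P_fP_g\|_1\leq Ce^{-c(m-n)}\).
\end{lemma}

\begin{proof}
As \(\|P_fP_g\|_1\leq9\), we may assume that \(m-n\) is larger than a constant. Let \(y,z\in X\) satisfy \(G(y,z)\geq m-1\), and let \(w=k_z-k_y\). Let \(U\) be the set where at least one of \(k_y\), \(k_z\) takes a value in \([n-1,n+1]\). We apply Proposition~\ref{prop:decay} with \(s=n+1\), to \((y,z)\) and to \((z,y)\). It gives
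\[\sup_U|w|\leq\delta~,\qquad\|w'\|_{L^2(U)}\leq\delta~,\qquad\text{where }\delta=Ce^{-c(m-n)}\leq1~.\]
In particular, both \(k_y\) and \(k_z\) take their values in \([n-2,n+2]\) on \(U\), so each has energy at most \(4\) on \(U\). Since \(G(y,y)\) and \(G(z,z)\) are at least \(m-1>n+1\), the measures \(\mu_y^f\) and \(\mu_z^f\) have no atom, and they are carried by \(U\). Hence
\[\|\mu_z^f-\mu_y^f\|_1\leq\int_U|w|\,|k_y'|^2\dd x+\int_U|w'|\big(|k_y'|+|k_z'|\big)\dd x\leq8\delta~.\]

Now let \(y\in X\) be arbitrary. The measure \(\mu_y^g\) is carried by \(\{z\mid G(y,z)\geq m-1\}\), and its total mass is \(g(0)=0\). Therefore
\[P_f\mu_y^g=\int_X\big(\mu_z^f-\mu_y^f\big)\dd\mu_y^g(z)\]
has norm at most \(24\delta\). The lemma follows by integrating over \(y\).
\end{proof}

To pass from the total variation to the energy, we use the argument of Krein and Lax \cite{Lax}.

\begin{proof}[Proof of Proposition~\ref{prop:operators}]
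Let \(\M\) be the space of finite measures \(\mu\) for which there is \(k_\mu\in\D_o\) such that \(\int u\dd\mu=\E(u,k_\mu)\) for all bounded \(u\in\D_o\). The function \(k_\mu\) is unique. The space \(\M\) contains the Dirac masses, so the \(k_\mu\) form a dense subspace of \(\D_o\). We endow \(\M\) with the positive semi-definite form \((\mu\mid\nu)=\E(k_\mu,k_\nu)\), and write \(\|\mu\|_\E=(\mu\mid\mu)^{1/2}\).

By \eqref{eq:mass} and \eqref{eq:mu represents}, for every finite measure \(\mu\) we have \(P_f\mu\in\M\), with
\begin{equation}\label{eq:smoothing}
\E(u,k_{P_f\mu})=\int_X\E(u,F\circ k_y)\dd\mu(y)\quad\text{for all }u\in\D_o~,\qquad\|P_f\mu\|_\E\leq\sqrt2\,\|\mu\|_1~.
\end{equation}
Take \(u=k_\nu\) with \(\nu\in\M\). Since \(F\circ k_y\) is a bounded element of \(\D_o\), we get
\[(P_f\mu\mid\nu)=\iint F(G(x,y))\dd\nu(x)\dd\mu(y)~.\]
As \(G\) is symmetric, \(P_f\) is a symmetric operator on \(\M\).

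Let \(Q\) be a non-empty product of operators of the form \(P_f\), and assume that \(Q\) is symmetric on \(\M\). We claim that
\begin{equation}\label{eq:krein}
\|Q\mu\|_\E\leq\|Q\|_1\|\mu\|_\E\qquad\text{for all }\mu\in\M~.
\end{equation}
Indeed, \(\|Q^j\mu\|_\E^2=(Q^{2j}\mu\mid\mu)\leq\|Q^{2j}\mu\|_\E\|\mu\|_\E\). By induction, if \(N\) is a power of \(2\), then
\[\|Q\mu\|_\E^N\leq\|Q^N\mu\|_\E\,\|\mu\|_\E^{N-1}~.\]
By \eqref{eq:smoothing}, \(\|Q^N\mu\|_\E\leq C_Q\|Q\|_1^{N-1}\|\mu\|_1\), where \(C_Q\) does not depend on \(N\). Taking \(N\)-th roots and letting \(N\to\infty\) proves \eqref{eq:krein}.

With \(Q=P_f\), we see that \(k_\mu\mapsto k_{P_f\mu}\) is well defined and extends to a self-adjoint operator \(T_f\) on \(\D_o\) of norm at most \(3\). By \eqref{eq:mu represents}, \(T_fk_y=F\circ k_y\), and this determines \(T_f\). To prove \eqref{eq:orthogonality}, we may take adjoints and assume \(n\leq m\). With \(Q=P_gP_fP_fP_g\), we obtain
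\[\|T_fT_g\|^2=\|T_gT_fT_fT_g\|\leq9\,\|P_fP_g\|_1~,\]
and we conclude by Lemma~\ref{lem:TV}.
\end{proof}

\subsection{The kernel of hyperbolic type}

We recall the Cotlar--Stein lemma \cite[Chapter VII, \S2]{Stein}: if finitely many operators \(A_n\) on a Hilbert space satisfy \(\|A_n^*A_m\|\leq\gamma(n-m)^2\) and \(\|A_nA_m^*\|\leq\gamma(n-m)^2\) for some \(\gamma\colon\mathbb Z\to[0,\infty)\), then \(\|\sum_nA_n\|\leq\sum_{i\in\mathbb Z}\gamma(i)\).

\begin{lemma}\label{lem:cotlar}
For each \(n\geq0\), let \(f_n\) and \(g_n\) be bumps at level \(n\). Let \(\lambda_{n,m}\) be real numbers with \(|\lambda_{n,m}|\leq\lambda(m-n)\) for some function \(\lambda\) on \(\mathbb Z\). Then for every \(J\),
\[\Big\|\sum_{n\leq J}T_{f_n}\Big\|\leq C~,\qquad\Big\|\sum_{n,m\leq J}\lambda_{n,m}T_{f_n}T_{g_m}\Big\|\leq C\sum_{j\in\mathbb Z}\lambda(j)\,e^{-c_1|j|/2}~.\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:orthogonality} and the Cotlar--Stein lemma. For the second one, fix \(j\) and let \(A_n=T_{f_n}T_{g_{n+j}}\). Each of \(A_n^*A_m\) and \(A_nA_m^*\) is a product of four operators. Applying \eqref{eq:orthogonality} to the two middle factors bounds its norm by \(Ce^{-c_1|n-m|}\). Applying it to the first two and to the last two factors bounds its norm by \(Ce^{-2c_1|j|}\). The norm is thus at most \(Ce^{-c_1|j|}e^{-c_1|n-m|/2}\). The Cotlar--Stein lemma gives \(\|\sum_n\lambda_{n,n+j}A_n\|\leq C\lambda(j)e^{-c_1|j|/2}\), and we sum over \(j\).
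\end{proof}

Fix a smooth function \(\chi\), supported in \([-1,1]\), whose translates \(\chi_n=\chi(\cdot-n)\), \(n\geq 0\), sum to \(1\) on \([0,\infty)\). We extend the notation \(T_f\) by linearity to scalar multiples of bumps. Let \(\varphi\) be a function on \([0,\infty)\) with \(\|\varphi\|_{C^2}<\infty\). By Lemma~\ref{lem:cotlar}, the partial sums of
\[T_\varphi\coloneqq\sum_{n\geq0}T_{\varphi\chi_n}\]
are uniformly bounded. On each \(k_y\), only finitely many terms are non-zero. So the series converges strongly to a self-adjoint operator, which depends linearly on \(\varphi\), and
\begin{equation}\label{eq:T phi}
\|T_\varphi\|\leq C\|\varphi\|_{C^2}~,\qquad\E(T_\varphi k_x,k_y)=\int_0^{G(x,y)}\varphi(s)\dd s~.
\end{equation}
In particular, \(T_1=\Id\).

\begin{lemma}\label{lem:inverse}
There is \(\varepsilon_0=\varepsilon_0(D,L)>0\) with the following property. If \(\theta\) is a bounded \(C^2\) function on \([0,\infty)\) with \(|\theta'|\leq1\) and \(|\theta''|\leq1\), then \(T_{e^{-\varepsilon\theta}}\) is a positive operator for all \(0\leq\varepsilon\leq\varepsilon_0\).
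\end{lemma}

\begin{proof}
Let \(0<\varepsilon\leq\min(1,c_1/4)\). We write
\[e^{-\varepsilon\theta}\chi_n=e^{-\varepsilon\theta(n)}(\chi_n+\varepsilon f_n)~,\qquad e^{\varepsilon\theta}\chi_n=e^{\varepsilon\theta(n)}(\chi_n+\varepsilon g_n)~.\]
By the assumptions on \(\theta'\) and \(\theta''\), the functions \(\chi_n\), \(f_n\) and \(g_n\) become bumps at level \(n\) after division by an absolute constant. The operator \(T_{e^{-\varepsilon\theta}}T_{e^{\varepsilon\theta}}-\Id\) is the strong limit, as \(J\to\infty\), of
\[\sum_{n,m\leq J}\Big[(q_{n,m}-1)\,T_{\chi_n}T_{\chi_m}+\varepsilon q_{n,m}\big(T_{f_n}T_{\chi_m}+T_{\chi_n}T_{g_m}+\varepsilon T_{f_n}T_{g_m}\big)\Big]~,\]
where \(q_{n,m}=e^{\varepsilon(\theta(m)-\theta(n))}\). Since \(\theta\) is \(1\)-Lipschitz, all the coefficients are bounded in absolute value by \(\varepsilon(1+|m-n|)e^{\varepsilon|m-n|}\). By Lemma~\ref{lem:cotlar},
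\[\big\|T_{e^{-\varepsilon\theta}}T_{e^{\varepsilon\theta}}-\Id\big\|\leq C\varepsilon\sum_{j\in\mathbb Z}(1+|j|)\,e^{-c_1|j|/4}~.\]
The right-hand side does not depend on \(\theta\). We choose \(\varepsilon_0\) so that it is less than \(1\) for \(\varepsilon\leq\varepsilon_0\). For such \(\varepsilon\), the operator \(T_{e^{-\varepsilon\theta}}\) is surjective and self-adjoint, hence invertible.

Since \(\theta\) is bounded, \eqref{eq:T phi} shows that \(\varepsilon\mapsto T_{e^{-\varepsilon\theta}}\) is continuous for the operator norm. The minimum of the spectrum is then a continuous function of \(\varepsilon\in[0,\varepsilon_0]\). It equals \(1\) at \(\varepsilon=0\) and never vanishes, so it is positive.
\end{proof}

\begin{theorem}\label{thm:kernel}
For \(0<t\leq t_0\coloneqq\varepsilon_0/2\), the kernel \(1-e^{-2tG}\) is of positive type on \(X\), and \(e^{tR}\) is a kernel of hyperbolic type on \(X\).
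\end{theorem}

\begin{proof}
For \(N\geq1\), the function \(\theta_N(s)=N\tanh(s/N)\) satisfies the assumptions of Lemma~\ref{lem:inverse}. By \eqref{eq:T phi}, the kernel
\[(x,y)\mapsto\int_0^{G(x,y)}e^{-2t\theta_N(s)}\dd s\]
is of positive type. As \(N\to\infty\), it converges pointwise to \((1-e^{-2tG})/2t\), which proves the first assertion. By \eqref{eq:gromov product}, the kernel \eqref{eq:hyp type} for \(\beta=e^{tR}\) is
\[e^{tR(o,x)}e^{tR(o,y)}\big(1-e^{-2tG(x,y)}\big)~,\]
which proves the second one.
\end{proof}

\begin{corollary}\label{cor:embedding}
For \(0<t\leq t_0\), there are a continuous representation \(\rho_t\colon\Aut(X)\to\Isom(\H^\infty)\) and a \(\rho_t\)-equivariant map \(\iota_t\colon X\to\H^\infty\) such that \(\cosh d_{\H^\infty}(\iota_t(x),\iota_t(y))=e^{tR(x,y)}\). In particular,
\begin{equation}\label{eq:rough}
0\leq d_{\H^\infty}\big(\iota_t(x),\iota_t(y)\big)-tR(x,y)\leq\ln2~.
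\end{equation}
\end{corollary}

\begin{proof}
The kernel \(e^{tR}\) is continuous and \(\Aut(X)\)-invariant, so \S\ref{sec:hyp} provides an equivariant map into a separable hyperbolic space. If this space has finite dimension, we enlarge it by adding a trivial summand to the representation. Each vector \(\iota_t(x)\) has an open stabiliser in \(\Aut(X)\), and the stabiliser of \(o\) preserves a Hilbert norm. Continuity follows by density. Finally, \(\ln p\leq\cosh^{-1}p\leq\ln(2p)\) for \(p\geq1\).
\end{proof}

We will use the Klein model centred at \(\iota_t(o)\). There, \(\iota_t(x)\) is represented by the vector \(v_t(x)\coloneqq e^{-tR(o,x)}\iota_t(x)=(1,h_t(x))\), and
\begin{equation}\label{eq:klein}
B\big(v_t(x),v_t(y)\big)=1-\langle h_t(x),h_t(y)\rangle=e^{-2tG(x,y)}~.
\end{equation}

\section{Exotic representations via effective resistance}\label{sec:rep}

In this section, we prove Theorem~\ref{thm:groups}. Let \(\Gamma\) be an infinite group with a finite generating set \(S\) not containing \(1\). Its Cayley graph \(X\) has one edge from \(g\) to \(gs\) for each \(g\in\Gamma\) and \(s\in S\), and we take \(o=1\). The group \(\Gamma\) is of type \(\mathrm{FP}_2(\F)\) exactly when \(H_1(X;\F)\) is a finitely generated \(\F\Gamma\)-module, and this holds for all finitely presented groups. We assume that this is the case. Then \(X\) is a \((2|S|,L)\)-graph for some \(L\), and we restrict \(\rho_t\) to \(\Gamma<\Aut(X)\).

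\subsection{The speed of the random walk}

Let \(\mathbf D\) be the Hilbert space of functions on \(\Gamma\) of finite energy, modulo constants. The gradient identifies it with a closed invariant subspace of the \(\ell^2\)-space of the edges. It splits as an orthogonal sum \(\mathbf D_0\oplus\mathbf{HD}\), where \(\mathbf D_0\) is the closure of the finitely supported functions and \(\mathbf{HD}\) consists of the harmonic functions. The number \(\betti(\Gamma)\) is the von Neumann dimension of \(\mathbf{HD}\), see \cite{BV} and \cite[\S10.8]{LP}.

The map \(b(g)\coloneqq k_g\in\mathbf D\) is a cocycle, \(b(gh)=b(g)+g\cdot b(h)\), and \(\|b(g)\|^2=R(1,g)\). We write \(b=b_0+b_1\) according to the above splitting. For \(s\in S\), the vector \(b(s)\) is the orthogonal projection onto \(\mathbf D\) of the indicator function of the edge from \(1\) to \(s\). By the definition of the von Neumann dimension,
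\begin{equation}\label{eq:betti}
\betti(\Gamma)=\sum_{s\in S}\|b_1(s)\|^2~.
\end{equation}

Let \((Z_n)\) be the simple random walk on \(X\) started at \(1\), let \(M\) be its Markov operator on \(\ell^2(\Gamma)\), and let \(\Delta=2|S|(\Id-M)\). The energy of \(u\in\ell^2(\Gamma)\) is \(\langle\Delta u,u\rangle\). Hence
\begin{equation}\label{eq:wired}
\begin{split}
\|b_0(g)\|^2&=\sup_{u\in\ell^2(\Gamma)}\big(2\langle u,\delta_g-\delta_1\rangle-\langle\Delta u,u\rangle\big)\\
&=\lim_{\lambda\searrow0}\big\langle(\Delta+\lambda)^{-1}(\delta_g-\delta_1),\delta_g-\delta_1\big\rangle
=\lim_{\lambda\searrow0}2\big\langle(\Delta+\lambda)^{-1}\delta_1,\delta_1-\delta_g\big\rangle~,
\end{split}
\end{equation}
where the limits are increasing.

\begin{proposition}\label{prop:speed}
For \(0<t\leq t_0\), almost surely,
\[\frac1n\,d_{\H^\infty}\big(\iota_t(1),\iota_t(Z_n)\big)\longrightarrow\frac t{|S|}\,\betti(\Gamma)~.\]
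\end{proposition}

\begin{proof}
The vector \(\sum_{s\in S}(b_1(s)+b_1(s^{-1}))\) of \(\mathbf{HD}\) is orthogonal to every harmonic function, so it is zero. By the cocycle relation, \(b_1(Z_n)\) is a martingale. Its increments are orthogonal, and \eqref{eq:betti} gives \(\mathbb E\|b_1(Z_n)\|^2=n\betti(\Gamma)/|S|\).

As \(\Gamma\) is infinite, \(M\) has no non-zero fixed vector. By \eqref{eq:wired} and the spectral theorem,
\[\mathbb E\|b_0(Z_n)\|^2=\lim_{\lambda\searrow0}2\big\langle(\Delta+\lambda)^{-1}(\Id-M^n)\delta_1,\delta_1\big\rangle=\frac1{|S|}\sum_{j<n}\langle M^j\delta_1,\delta_1\rangle=o(n)~.\]
Thus \(\mathbb E\,R(1,Z_n)/n\to\betti(\Gamma)/|S|\). We conclude by \eqref{eq:rough} and Kingman's subadditive ergodic theorem.
\end{proof}

\subsection{Irreducibility}

\begin{proposition}\label{prop:nonelem}
For \(0<t\leq t_0\), the representation \(\rho_t\) of \(\Gamma\) is non-elementary if and only if \(\betti(\Gamma)>0\).
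\end{proposition}

\begin{proof}
Suppose that \(\betti(\Gamma)=0\), so that \(b=b_0\). If \(\Gamma\) is amenable, it has no non-abelian free subgroup, and \(\rho_t\) is elementary. Otherwise \(\Delta\) is invertible by Kesten's theorem, and \(R\) is bounded on \(\Gamma\) by \eqref{eq:wired}. Then \(\rho_t\) has a bounded orbit, hence a fixed point.

Conversely, suppose that \(\rho_t\) is elementary. By Proposition~\ref{prop:speed}, it suffices to find \(p\in\H^\infty\) such that \(d_{\H^\infty}(p,Z_np)=o(n)\) almost surely. This is clear if there is a fixed point in \(\H^\infty\).

If a point at infinity is fixed, we use the upper half-space model with this point at \(\infty\). Then each \(g\in\Gamma\) acts as a similarity of ratio \(e^{\tau(g)}\), where \(\tau\colon\Gamma\to\R\) is a homomorphism. Let \(p\) be a point of height \(1\) and let \(m_n=\max_{j\leq n}|\tau(Z_j)|\). The walk is symmetric, so \(m_n=o(n)\) almost surely. For \(j<n\), the Euclidean distance from \(Z_jp\) to \(Z_{j+1}p\) is at most \(Ke^{m_n}\), for some constant \(K\). The height of \(Z_np\) is at least \(e^{-m_n}\). Hence
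\[\cosh d_{\H^\infty}(p,Z_np)\leq1+\tfrac12K^2n^2e^{3m_n}~,\]
which gives the claim.

In the remaining case, \(\Gamma\) preserves a geodesic line and some generator reverses its orientation. The average of the affine maps of this line given by the \(s^{\pm1}\), \(s\in S\), then has slope less than \(1\), so it has a fixed point \(p\). With this choice, \(Z_np\) is a martingale on the line with bounded increments, and the claim follows again.
\end{proof}

\begin{proposition}\label{prop:exotic}
Suppose that \(\betti(\Gamma)>0\) and \(0<t<t_0\). The closed hyperbolic subspace spanned by the limit set of \(\rho_t(\Gamma)\) is infinite-dimensional, and \(\Gamma\) acts irreducibly on it.
\end{proposition}

\begin{proof}
This subspace is invariant. Any invariant closed hyperbolic subspace contains an orbit, so its boundary contains the limit set. Together with Proposition~\ref{prop:nonelem}, this proves irreducibility.

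Let \(n\geq2\). Since \(\rho_{t_0}\) is non-elementary, there are distinct unit vectors \(\zeta^1,\dots,\zeta^n\) and sequences \((g^i_j)_j\) in \(\Gamma\) such that \(h_{t_0}(g^i_j)\to\zeta^i\). By \eqref{eq:klein}, as \(j,j'\to\infty\),
\[1-\big\langle h_t(g^i_j),h_t(g^{l}_{j'})\big\rangle\longrightarrow\big(\tfrac12\|\zeta^i-\zeta^l\|^2\big)^{t/t_0}~.\]
The case \(i=l\) shows that \(v_t(g^i_j)\) converges to a point \(\xi^i\) of the limit set of \(\rho_t(\Gamma)\). The right-hand side is then \(B(\xi^i,\xi^l)\). By a theorem of Schoenberg \cite{Schoenberg}, for distinct points of a Hilbert space and \(0<\alpha<2\), the matrix \((\|\zeta^i-\zeta^l\|^\alpha)_{i,l}\) is invertible. So \(\xi^1,\dots,\xi^n\) are linearly independent.
\end{proof}

\subsection{Convex cocompactness and conformal dimension}

A representation of \(\Gamma\) is \emph{convex cocompact} if \(\Gamma\) acts properly and cocompactly on a non-empty, closed, convex and locally compact subset of \(\H^\infty\). Such a subset is a proper \(\CAT(-1)\) space. By a theorem of Xu \cite[Theorem 1.1]{Xu}, a representation of a finitely generated group is convex cocompact if and only if its orbit maps are quasi-isometric embeddings. In view of \eqref{eq:rough} and of the inequality \(R\leq d_X\), the question is thus whether \(R\) grows linearly.

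Let \(\Gamma\) be a non-elementary hyperbolic group. We denote by \((\cdot\mid\cdot)_x\) the Gromov product for \(d_X\), and we omit the base point when it is \(1\). Let \(d_\infty\) be a visual metric on \(\partial\Gamma\), comparable to \(e^{-a(\cdot\mid\cdot)}\) for some \(a>0\). The number \(\Cdim(\partial\Gamma)\) is the infimum of the \(Q\) for which there is a metric \(\delta\) on \(\partial\Gamma\), quasisymmetrically equivalent to \(d_\infty\), and a measure \(\nu\) that gives mass comparable to \(r^Q\) to every \(\delta\)-ball of radius \(r\leq\operatorname{diam}_\delta\partial\Gamma\).

The proof of the next proposition follows the method of Bourdon--Pajot \cite{BP} and Bourdon \cite{Bourdon16}. We give the details, since we need a linear bound.

\begin{proposition}\label{prop:cc}
If \(\Gamma\) is a non-elementary hyperbolic group with \(\Cdim(\partial\Gamma)<2\), then \(\rho_t\) is convex cocompact for \(0<t\leq t_0\).
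\end{proposition}

\begin{proof}
Fix \(\delta\) and \(\nu\) as above, with \(Q<2\). In this proof, \(K\) denotes constants that depend only on these data and on \(X\).

\emph{Step 1: Lipschitz functions have extensions of finite energy.} For each \(g\in\Gamma\), choose \(\xi_g\in\partial\Gamma\) with \((g\mid\xi_g)\geq|g|-K\). Let \(B_g\) be the \(d_\infty\)-ball of centre \(\xi_g\) and radius \(Ke^{-a|g|}\), where \(K\) is so large that \(\xi_{g'}\in B_g\) for every neighbour \(g'\) of \(g\). Let \(r_g\) be its diameter for \(\delta\). By quasisymmetry, \(B_g\) contains a \(\delta\)-ball of radius \(r_g/K\), so \(r_g^Q\leq K\nu(B_g)\). The balls \(B_g\) with \(|g|=n\) have uniformly bounded overlap, hence \(\sum_{|g|=n}r_g^Q\leq K\). A quasisymmetry of a compact uniformly perfect space is Hölder continuous \cite[Corollary 11.5]{Heinonen}, so \(r_g\) decays exponentially with \(|g|\). As \(Q<2\), it follows that \(\sum_gr_g^2<\infty\). Thus if \(f\) is \(\lambda\)-Lipschitz for \(\delta\), the function \(g\mapsto f(\xi_g)\) has energy at most \(K\lambda^2\).

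\emph{Step 2: cut-off functions.} We claim that there is \(K_0\) such that the following holds for every sufficiently large integer \(\ell\). If \(x^-,x,x^+\) are vertices that lie in this order on a geodesic, with \(d_X(x,x^\pm)=\ell\), then there is \(u\colon\Gamma\to[0,1]\) of energy at most \(K_0\) such that
\begin{equation}\label{eq:cutoff}
u(g)=1\ \text{ if }(g\mid x^+)_x\geq\ell/2~,\qquad u(g)=0\ \text{ if }(g\mid x^-)_x\geq\ell/2~.
\end{equation}
We may assume \(x=1\). Let \(\xi^\pm=\xi_{x^\pm}\). Since \((x^-\mid x^+)=0\), hyperbolicity gives \((\xi^-\mid\xi^+)\leq K\) for large \(\ell\). By compactness of \(\partial\Gamma\), we get \(\delta(\xi^-,\xi^+)\geq3\kappa\) for a constant \(\kappa>0\). Choose a \(\kappa^{-1}\)-Lipschitz function \(f\colon\partial\Gamma\to[0,1]\) that equals \(1\) on the \(\kappa\)-ball around \(\xi^+\) and \(0\) on the \(\kappa\)-ball around \(\xi^-\). If \((g\mid x^\pm)\geq\ell/2\), then \((\xi_g\mid\xi^\pm)\geq\ell/2-K\), so \(\delta(\xi_g,\xi^\pm)<\kappa\) when \(\ell\) is large. By Step 1, the function \(u(g)=f(\xi_g)\) is as required.

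\emph{Step 3: summation along a geodesic.} Fix a large \(\ell\). Let \(\gamma\) be a geodesic of length \(n\ell\) between two vertices, with \(n\geq2\), and let \(x_j=\gamma(j\ell)\). For \(0<j<n\), let \(u_j\) be the function given by Step 2 for \((x_{j-1},x_j,x_{j+1})\). Let \(g\in\Gamma\) and let \(\gamma(p)\) be a point of \(\gamma\) nearest to \(g\). By hyperbolicity, \(d_X(g,\gamma(i))\) differs from \(d_X(g,\gamma(p))+|i-p|\) by at most \(K\), for all \(i\). Hence \((g\mid x_{j+1})_{x_j}\geq\ell-K\) if \(p\geq(j+1)\ell\), and \((g\mid x_{j-1})_{x_j}\geq\ell-K\) if \(p\leq(j-1)\ell\). In both cases, \eqref{eq:cutoff} shows that \(u_j\) takes the same value at \(g\) and at all its neighbours.

So on each edge, at most two of the \(u_j\) are non-constant. The sum \(u=\sum_ju_j\) therefore has energy at most \(2K_0(n-1)\), while \(u(x_n)-u(x_0)=n-1\). This gives
\[R(x_0,x_n)\geq\frac{n-1}{2K_0}~.\]
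By \eqref{eq:rough}, \(\iota_t\) is a quasi-isometric embedding of \(\Gamma\), and Xu's theorem applies.
\end{proof}

Hyperbolic groups are finitely presented, so this also proves Corollary~\ref{cor:cat}.

For the converse, we use the following theorem of Bourdon and Kleiner \cite[Theorem 3.8]{BK}. Let \(\Gamma\) be a one-ended hyperbolic group and \(p\geq1\). Then \(p>\Cdim(\partial\Gamma)\) if and only if the points of \(\partial\Gamma\) are separated by the continuous functions on \(\Gamma\cup\partial\Gamma\) whose gradient on \(\Gamma\) is in \(\ell^p\).

\begin{proposition}\label{prop:converse}
If \(\Gamma\) is one-ended and \(\rho_t\) is convex cocompact, then \(\Gamma\) is hyperbolic and \(\Cdim(\partial\Gamma)<2\).
\end{proposition}

\begin{proof}
The map \(\iota_t\) is a quasi-isometric embedding into a Gromov hyperbolic space. So \(\Gamma\) is hyperbolic, and \(v_t\) extends to a continuous map from \(\Gamma\cup\partial\Gamma\) to the closed Klein ball, which sends \(\partial\Gamma\) injectively into the sphere. For \(x\in\Gamma\), the function \(k_x\) has finite energy, and by \eqref{eq:klein},
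\[k_x(g)=-\frac1{2t}\ln B\big(v_t(x),v_t(g)\big)~.\]
As \(v_t(x)\) lies in the open ball, this formula extends \(k_x\) continuously to \(\partial\Gamma\). Let \(\xi\neq\eta\) in \(\partial\Gamma\). When \(x\to\xi\), the value \(k_x(\xi)\) tends to \(+\infty\), while \(k_x(\eta)\) has a finite limit. So some \(k_x\) separates \(\xi\) from \(\eta\), and the theorem of Bourdon and Kleiner applies with \(p=2\).
\end{proof}

\section{Comparison with other constructions}\label{sec:comparison}

In this last section, we place \(\rho_t\) among the known representations, and we show that the hypothesis on cycles cannot be removed. Nothing here is used in the proofs above.

\subsection{Trees and affine actions}

On a tree, the effective resistance is the graph distance. In this case, \(\iota_t\) is the embedding of Burger, Iozzi and Monod \cite{BIM}, which exists for every \(t>0\).

For any \((D,L)\)-graph, \ref{T1} gives
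\[\lim_{t\to0}\frac{d_{\H^\infty}(\iota_t(x),\iota_t(y))}{\sqrt{2t}}=\sqrt{R(x,y)}=\E(k_x-k_y)^{1/2}~.\]
Thus \((\rho_t)\) is a deformation, from curvature zero to negative curvature, of the affine isometric action given by the cocycle \(b\). Not every affine action can be deformed into a non-elementary one. For example, \(\mathrm{PU}(1,n)\) acts properly on a Hilbert space, but for \(n\geq2\) it has no continuous non-elementary action on \(\H^\infty\) \cite{RS}.

\subsection{Relation with the model of convex bodies}

The representations of \cite{DP,FLX} are given by the same formula, with the graph replaced by a disc. Consider the functions of mean zero on the unit circle, normed by the Dirichlet integral of their harmonic extension. The Green function of this space is
\[G(e^{i\alpha},e^{i\alpha'})=\sum_{n\geq1}\frac{\cos n(\alpha-\alpha')}{\pi n}=-\frac1\pi\ln\big|e^{i\alpha}-e^{i\alpha'}\big|~.\]
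It is infinite on the diagonal, so the vectors in \eqref{eq:klein} are now isotropic, and their products are \(|e^{i\alpha}-e^{i\alpha'}|^{2t/\pi}\). For \(0<t<\pi\), this is, up to a constant factor, the kernel on the limit set of the Delzant--Py representation of parameter \(t/\pi\). For \(t=\pi/2\), it equals \(2|\sin\frac{\alpha-\alpha'}2|\). This is a constant multiple of the mixed area of two unit segments of directions \(\alpha/2\) and \(\alpha'/2\), and such segments form the limit set in \cite{FLX}.

\subsection{The role of short cycles}\label{sec:necessity}

The constant \(t_0\) has to depend on \(L\). On a cycle of length \(4m\), take four equally spaced vertices. The resistance is \(3m/4\) between consecutive ones and \(m\) between opposite ones. The matrix \(e^{tR}\) on these vertices has the two eigenvalues \(1+e^{tm}\pm2e^{3tm/4}\). Both are positive when \(tm\) is large, which is impossible for the Gram matrix of vectors in a Lorentzian space.

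Finally, Theorem~\ref{thm:groups} does not extend to all finitely generated groups. Osin \cite{Osin09} constructed finitely generated torsion groups with positive first \(\ell^2\)-Betti number, and all their actions on \(\H^\infty\) are elementary. The proofs of Propositions~\ref{prop:speed} and~\ref{prop:nonelem} use only the existence of \(\iota_t\). Hence on a Cayley graph of such a group, there is no \(t>0\) for which \(e^{tR}\) is a kernel of hyperbolic type.

\end{document}
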